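\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Ad{{\mathbb A}}
\def\G{{\mathbf G}}
\def\cA{{\mathcal A}}
\def\cM{{\mathcal M}}
\def\cF{{\mathcal F}}
\def\cX{{\mathcal X}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\p{{\mathfrak p}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\fa{{\mathfrak a}}
\def\fl{{\mathfrak l}}
\def\fL{{\mathfrak L}}
\def\fsl{{\mathfrak{sl}}}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
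\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[On the Krull dimension of Iwasawa algebras]{On the Krull dimension of Iwasawa algebras and separation of Hecke eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact $p$-adic analytic group with Lie algebra $\g$. We prove that the Krull dimension of $\F_p[[G]]$ is at least $\beta+r+s$. Here $\beta$ is the dimension of a Borel subalgebra of $\g\otimes\overline\Q_p$, $r$ is the $\Q_p$-rank of $\g/\rad\g$, and $s$ is the number of simple factors of its anisotropic kernel. In particular the Krull dimension exceeds $\frac12\dim G$ for every infinite $G$. Ardakov's lower bound, the maximal length of a chain of subalgebras, can be as small as $\sqrt{\dim G+1}$. We deduce that the equality of these two invariants, conjectured by Ardakov and Brown, fails whenever $\g/\rad\g$ is not quasi-split. The proof rests on a $p$-adic separation estimate for Hecke eigenvalues on definite unitary groups.
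\end{abstract}

\maketitle

Let $G$ be a compact $p$-adic analytic group with Lie algebra $\g$. The Iwasawa algebra $\Omega_G=\F_p[[G]]$ is Noetherian, and its Krull dimension $\kappa(\g)$, in the sense of Gabriel and Rentschler, depends only on $\g$. K.~Ardakov \cite{A} proved that $\lambda(\g)\leqslant\kappa(\g)\leqslant\dim\g$, where $\lambda(\g)$ is the maximal length of a chain of $\Q_p$-subalgebras of $\g$. The equality $\kappa=\lambda$ was proposed by K.~Ardakov and K.~A.~Brown \cite[Question D]{AB}. It is known for solvable algebras and for some small split ones, see \cite{A} and the paper of J.~Timmins \cite{Ti}.

For a semisimple $\g$ the Krull dimension of the enveloping algebra was found by T.~Levasseur \cite{Le}. It is the dimension $\beta(\g)$ of a Borel subalgebra over the algebraic closure, so it does not depend on the form of $\g$. An Iwasawa algebra, on the other hand, is built from a group, and extension of scalars produces no new subgroups. The gap between $\lambda$ and $\beta$ can be large: if $D$ is a central division algebra of prime degree $n$ over $\Q_p$, then $\fsl_1(D)$ has dimension $n^2-1$, while $\lambda=n$.

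The aim of this paper is to show that the Borel subalgebra contributes to $\kappa$ even when it is not defined over $\Q_p$. For every $p$ and every $\g$ we prove (Theorem \ref{main}) that
$$\kappa(\g)\geqslant\beta(\g)+r(\g)+s(\g),$$
where $r$ is the $\Q_p$-rank of $\g/\rad\g$ and $s$ is the number of simple factors of its anisotropic kernel. In the example above this gives $\kappa\geqslant n(n+1)/2$. The right-hand side exceeds $\lambda(\g)$ exactly when $\g/\rad\g$ is not quasi-split, so $\kappa\neq\lambda$ for all such algebras. We prove no new upper bound. In particular the value of $\kappa$ for split simple algebras \cite[Question F]{AB} is not decided here.

The missing subgroups are replaced by Hecke operators, which are commuting endomorphisms of a free Iwasawa module. One needs a system of eigenvalues whose fiber has dimension at most that of the flag variety. The link between the dimension of such fibers and commutative algebra over the Hecke ring is familiar from the work of T.~Gee and J.~Newton \cite{GN}. For quaternion algebras, sharp bounds for the fibers were obtained by V.~Pa\v{s}k\=unas \cite{Pa}, by G.~Dospinescu, V.~Pa\v{s}k\=unas and B.~Schraen \cite{DPS}, and by R.~Sorgdrager \cite{So}; see also \cite{ZH}. We do not use these results. We find one small fiber, for a division algebra of any degree, by counting: there are many systems of eigenvalues and they are $p$-adically far apart, so their fibers cannot all be large. The separation estimate combines a Rankin--Selberg argument of W.~Duke and E.~Kowalski \cite{DK} with a comparison of the archimedean and $p$-adic sizes of a determinant, in the spirit of \cite{BP}.

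The paper is arranged as follows. Section 1 collects preliminary inequalities for $\kappa$. In Section 2 we reduce the computation of $\lambda$ to the anisotropic kernel. In Section 3 we show that a small fiber forces a large Krull dimension, and we give a numerical criterion for its existence. In Section 4 we construct a family of automorphic forms, and in Section 5 we check the criterion for this family. The main theorem and its corollaries are obtained in Section 6.

\vspace{2ex}
{\bf Notation and conventions.}
\vspace{1ex}

Lie algebras are finite-dimensional over $\Q_p$. Modules over Iwasawa algebras are right modules, and $\Kdim$ is the Krull dimension \cite[Ch.~6]{MR}. We identify $\overline\Q_p$ with $\mathbb C$ and normalize its valuation by $\val(p)=1$. By $L$ we denote a sufficiently large finite extension of $\Q_p$, with ring of integers $O$ and uniformizer $\varpi$. The letters $c,C$ denote positive constants that do not depend on the parameter $k$ and may change from line to line.

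Let $\g$ be semisimple. We fix the Lie algebra $\fa$ of a maximal split torus of the adjoint group, its centralizer $\fl$, and a minimal parabolic subalgebra $\p=\fl\oplus\n$. The relative root spaces are denoted by $\g_\alpha$. The anisotropic kernel is $[\fl,\fl]=\m_1\oplus\dots\oplus\m_s$, with $\m_i$ simple over $\Q_p$. We put $r(\g)=\dim\fa$ and $s(\g)=s$. Thus $s=0$ if and only if $\g$ is quasi-split. For an arbitrary $\g$ the symbols $r$, $s$, $\m_i$ refer to $\g/\rad\g$.

Each $\m_i$ is the algebra $\fsl_1(D)$ of elements of reduced trace zero in a central division algebra $D$ of degree $n\geqslant2$ over a finite extension of $\Q_p$ \cite[Thm.~6.5]{PR}. For any $\g$ we denote by $\beta(\g)$ the dimension of a maximal solvable subalgebra of $\g\otimes\overline\Q_p$.

\section{Krull dimension and closed subgroups}

We begin with two standard facts. If $x$ is an injective, non-surjective endomorphism of a Noetherian module $N$, then the chain $x^iN$ gives
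\begin{equation}\label{inj}
\Kdim N\geqslant\Kdim(N/xN)+1.
\end{equation}
The rings $\Z_p[[G]]$ and $\Omega_{G\times\Z_p}=\Omega_G[[t]]$ are complete filtered rings with graded ring $\Omega_G[t]$, and $O[[G]]$ is finite over $\Z_p[[G]]$. Hence (cf.\ \cite{A})
\begin{equation}\label{central}
\Kdim O[[G]]\leqslant\kappa(\g)+1,\qquad \kappa(\g\oplus\Q_p)\leqslant\kappa(\g)+1.
\end{equation}

The next lemma is a version of the argument by which $\lambda\leqslant\kappa$ is proved in \cite{A}.

\begin{lemma}\label{sub}
If $\h$ is a proper subalgebra of $\g$, then $\kappa(\g)\geqslant\kappa(\h)+1$. If $\h$ is an ideal, then $\kappa(\g)\geqslant\kappa(\h)+\kappa(\g/\h)$.
\end{lemma}

\begin{proof}
Take $G$ uniform. By \cite[Prop.~4.31]{DDMS}, $\h$ is the Lie algebra of a closed subgroup $H$, which is normal if $\h$ is an ideal. The functor $I(N)=N\otimes_{\Omega_H}\Omega_G$ is exact. Put $e=\Kdim I(\F_p)$. We claim that $\Kdim N\geqslant m\geqslant0$ implies $\Kdim I(N)\geqslant m+e$ for finitely generated $N$.

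For $m=0$ this holds because $N$ has the quotient $\F_p$. If $m>0$, then $N$ has a descending chain with infinitely many factors of Krull dimension $\geqslant m-1$. We apply $I$ to this chain and use induction.

Thus $\kappa(\g)\geqslant\kappa(\h)+e$. If $\h\neq\g$, the module $I(\F_p)=\F_p[[H\backslash G]]$ has infinite length, so $e\geqslant1$. If $H$ is normal, then $e=\kappa(\g/\h)$.
\end{proof}

\section{Chains of subalgebras}

For an ideal $\h\subset\g$ we have $\lambda(\g)=\lambda(\h)+\lambda(\g/\h)$, as one sees by intersecting a chain with $\h$ and projecting it to $\g/\h$. In particular $\lambda=\kappa=\dim$ for solvable algebras. Analogues of the following proposition are known for algebraic groups over algebraically closed fields \cite{BLS} and over $\mathbb R$ \cite{Se}.

\begin{proposition}\label{length}
For every $\g$ we have
$$\lambda(\g)=\beta(\g)+r(\g)-\sum_{i=1}^{s}\bigl(\beta(\m_i)-\lambda(\m_i)\bigr).$$
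\end{proposition}

\begin{proof}
We may assume that $\g$ is semisimple. We have
$$\beta(\g)=\dim\rad\p+\sum\beta(\m_i),\qquad \lambda(\p)=\dim\rad\p+\sum\lambda(\m_i).$$
So it suffices to show that $\lambda(\g)=\lambda(\p)+r$. The subalgebras containing $\p$ correspond to the subsets of the set of $r$ simple relative roots. This gives $\lambda(\g)\geqslant\lambda(\p)+r$.

Chains of subalgebras with prescribed dimensions form a projective variety. If it has a $\Q_p$-point, then it has a $\Q_p$-point fixed by the split solvable group with Lie algebra $\fa+\n$ \cite[Prop.~15.2]{Bo}. Hence there is a chain of maximal length whose terms $\h$ are normalized by $\fa+\n$.

Let us show that $\h+\p$ is a subalgebra for such $\h$. Suppose that $0\neq Y\in\h\cap\g_{-\alpha}$ with $\alpha>0$. Complete $Y$ to an $\fsl_2$-triple with $X\in\g_\alpha$ and $H=[X,Y]\in\fl$. Then $H\in\h$. Since $\operatorname{ad}H$ is diagonalizable over $\Q_p$, we have $H\in\fa$, and $\alpha(H)=2$. Therefore $\g_\alpha=[H,\g_\alpha]\subset\h$, and $\g_{-\alpha}=(\operatorname{ad}Y)^2\g_\alpha\subset\h$.

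So $\h+\p$ is the sum of $\p$ and some root spaces, and in particular it is stable under $\fl$. It is also stable under $\n$, and it contains $[\h,\h]$. Thus it is a subalgebra.

At each step of our chain at least one of $\h\cap\p$ and $\h+\p$ grows. Hence the length of the chain is at most $\lambda(\p)+r$.
\end{proof}

\begin{lemma}\label{aniso}
We have $\lambda(\fsl_1(D))\leqslant\beta(\fsl_1(D))$. If $D$ has center $\Q_p$ and prime degree $n$, then $\lambda(\fsl_1(D))=n$.
\end{lemma}

\begin{proof}
For a Lie subalgebra $\h\subset D$, the ideal $[\h,\rad\h]$ acts nilpotently on $D$ by left multiplication, so it is zero. Thus all subalgebras are reductive. A proper reductive subalgebra of a reductive algebra cannot contain a Borel subalgebra, even over $\overline\Q_p$. So $\beta$ increases strictly along any chain, which proves the first assertion.

In the second case, a nonabelian subalgebra contains a simple anisotropic subalgebra $\h\cong\fsl_1(D')$. Since $n$ is prime, $\h$ generates $D$ as an associative algebra. Hence the corresponding faithful $n$-dimensional representation of $\h\otimes\overline\Q_p$ is irreducible, and primality of $n$ shows that $\h$ is absolutely simple. The Brauer class of $D$ is then a multiple of that of $D'$ \cite{Tits}. So $n$ divides the degree of $D'$, and $\h=\fsl_1(D)$. Thus every proper subalgebra lies in the trace zero part of a maximal subfield, which is abelian of dimension $n-1$.
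\end{proof}

\section{Commuting endomorphisms and their fibers}

Let $\g$ be any Lie algebra of dimension $d$, and let $\fL\subset\g$ be a lattice with $[\fL,\fL]\subset p\fL$. Put $G=\exp(p^2\fL)$ and $\Lambda=O[[G]]$. Let $A$ be the $p$-adic completion of $U(\fL\otimes O)$, and put $\cA=A[1/p]$. These rings are Noetherian, and $A/\varpi A$ is a polynomial ring in $d$ variables. Denote by $A_j$ the $O$-span of the products of at most $j$ elements of $\fL$.

The exponential series defines a homomorphism $\Lambda\to A$ (see \cite[\S10]{AW}). The logarithmic series shows that the $L$-span of its image is dense in $\cA$. Since $\val(p^{2m}/m!)\geqslant m$, we have
\begin{equation}\label{approx}
\operatorname{Im}(\Lambda\to A)\subset A_j+p^jA\qquad\text{for all } j.
\end{equation}

For a nonzero finitely generated $\cA$-module $S$, choose a finitely generated $A$-lattice $S^\circ\subset S$. Let $\delta(S)$ be the dimension of the support of $S^\circ/\varpi S^\circ$. We recall from \cite[\S3, Thm.~3.3]{AW} that $\delta(S)$ does not depend on the lattice, that $\delta$ of an extension is the maximum of $\delta$ of its two terms, and that
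\begin{equation}\label{grade}
\min\{i\mid\Ext^i_{\cA}(S,\cA)\neq0\}=d-\delta(S).
\end{equation}

Now let $M$ be a free $\Z_p[[G]]$-module of finite rank $h$, and let a commutative ring $T$ act on $M$ by module endomorphisms. Put $\cM=M\otimes_{\Z_p[[G]]}\cA$.

\begin{definition}
Let $y:T\to O$ be a ring homomorphism. Its \emph{fiber} is
$$S_y=\cM\Big/\sum_{t\in T}(t-y(t))\cM.$$
We call $y$ a \emph{point} of $M$ if $S_y\neq0$, and in this case we put $\delta(y)=\delta(S_y)$.
\end{definition}

These notions do not change when $L$ is enlarged, and we allow $L$ to depend on $y$.

\begin{proposition}\label{small}
Let $0<b<d$. If $M$ has a point $y$ with $\delta(y)\leqslant d-b$, then $\kappa(\g)\geqslant b+1$.
\end{proposition}

\begin{proof}
Since $\cM$ is Noetherian, there are finitely many elements $u_1,\dots,u_m$ of the form $t-y(t)$ with $S_y=\cM/\sum u_i\cM$. We regard $\cM$ as a module over the polynomial ring $P=L[u_1,\dots,u_m]$ and put $I=(u_1,\dots,u_m)$.

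{\bf Step 1.} Let $\cM'$ be a quotient of $\cM$ by a $P$-stable $\cA$-submodule, and let $S\subset\cM'$ be the submodule killed by $I$. We claim that $\Ext^l_{\cA}(S,\cM)=0$ for $l<b$.

The module $\bigoplus_e I^e\cM'$ is finitely generated over the Noetherian ring $\cA[X_1,\dots,X_m]$. So the Artin--Rees argument gives $S\cap I^e\cM'\subset IS=0$ for large $e$. The module $\cM'/I^e\cM'$ has a finite filtration whose factors are quotients of finite sums of copies of $S_y$. Hence $S=0$ or $\delta(S)\leqslant d-b$, and the claim follows from \eqref{grade}.

{\bf Step 2.} We construct $x_1,\dots,x_b\in\sum Ou_i$ such that $x_{i+1}$ is injective on $\cM_i=\cM/(x_1,\dots,x_i)\cM$. Suppose that $x_1,\dots,x_i$ are chosen and $i<b$. Let $S\subset\cM_i$ be the submodule killed by $I$. By Step 1 and the long exact sequences, $\Ext^l_{\cA}(S,\cM_i)=0$ for $l<b-i$. In particular $\Hom_{\cA}(S,\cM_i)=0$, so $S=0$.

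The $P$-module $\cM_i$ has finitely many associated primes. Indeed, if $\mathfrak q$ is a maximal associated prime, then the elements killed by $\mathfrak q$ form a nonzero $\cA$-submodule which is torsion-free over $P/\mathfrak q$. Passing to the quotient and repeating, we obtain a filtration with such factors. It is finite because $\cM_i$ is Noetherian over $\cA$.

No associated prime contains $I$, since $S=0$. As $L$ is infinite, some $O$-linear combination of $u_1,\dots,u_m$ lies outside all of them. We take it for $x_{i+1}$.

{\bf Step 3.} The module $\cM_b$ maps onto $S_y\neq0$, and it has a free resolution of length $b$. By \eqref{grade} we get $\delta(\cM_b)\geqslant d-b>0$, so $\cM_b$ is infinite-dimensional over $L$.

Let $N_i$ be the image of $M\otimes O$ in $\cM_i$. The operator $x_{i+1}$ is injective on $N_i$, and its cokernel maps onto $N_{i+1}$. By \eqref{inj} we obtain $\Kdim\Lambda\geqslant b+\Kdim N_b$.

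If $N_b/pN_b$ were finite, then $N_b$ would be finitely generated over $O$. Its $L$-span would then be a dense finite-dimensional subspace of the Banach space $\cM_b$, which is impossible. So $N_b/pN_b$ has infinite length. Since $p$ is injective on $N_b$, we get $\Kdim N_b\geqslant2$. Now \eqref{central} gives $\kappa(\g)+1\geqslant b+2$.
\end{proof}

Our next aim is to show that well separated points cannot all have large fibers.

\begin{lemma}\label{count}
Let $y_1,\dots,y_R$ be points of $M$ with $\delta(y_l)\geqslant e$ for all $l$. Let $t_1,\dots,t_R\in T$ be such that $\Delta=\det(y_l(t_i))\neq0$. Then for every positive integer $j\geqslant2\val(\Delta)/R$ we have
$$R\binom{j+e}{e}\leqslant2h\binom{2j+d}{d}.$$
\end{lemma}

\begin{proof}
Replacing the $t_i$ by suitable $O$-linear combinations, we may assume that $y_l(t_i)=0$ for $l<i$, and that the numbers $a_i=\val(y_i(t_i))$ have sum $\val(\Delta)$. We normalize the length of $O$-modules so that $O/pO$ has length $1$.

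A basis of $M$ identifies $\cM$ with $\cA^h$. Let $S_l^\circ$ be the image of $A^h$ in $S_{y_l}$, and let $Q$ be the image of $A_{2j}^h$ in $\bigoplus_l S_l^\circ/p^jS_l^\circ$. The length of $Q$ is at most $jh\binom{2j+d}{d}$.

By \eqref{approx} we have $t_iA_j^h\subset A_{2j}^h+p^jA^h$. So $Q$ contains the image of $t_iA_j^h$. This image has zero components for $l<i$, and its $i$-th component is the image of $y_i(t_i)A_j^h$.

One of the $h$ generators of $S_i^\circ/\varpi S_i^\circ$ spans a submodule $(A/\varpi A)/J$ of dimension $\geqslant e$. Some $e$ of the variables are algebraically independent modulo $J$. Hence $A_j^h$ contains $\binom{j+e}{e}$ elements that are linearly independent in $S_i^\circ/\varpi S_i^\circ$. Since $S_i^\circ$ is torsion-free, they span a free $O/p^jO$-module of this rank in $S_i^\circ/p^jS_i^\circ$.

Filtering $Q$ by the position of the first nonzero component, we see that its length is at least
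$$\sum_i(j-a_i)\binom{j+e}{e}\geqslant\frac{Rj}{2}\binom{j+e}{e}.$$
Comparison of the two estimates proves the lemma.
\end{proof}

\begin{corollary}\label{criterion}
Let $0<b<d$. Assume that for every large $k$ there are $R\geqslant ck^b$ points $y_l$ of $M$ and $R$ elements $t_i\in T$ with
$$\val\det(y_l(t_i))\leqslant CRk\log k.$$
Then $\kappa(\g)\geqslant b+1$.
\end{corollary}

\begin{proof}
Suppose that all points have $\delta(y)\geqslant d-b+1$. Lemma \ref{count} with $j=\lceil2Ck\log k\rceil$ shows that $k^b/(k\log k)^{b-1}$ is bounded, which is false. So Proposition \ref{small} applies to some point.
\end{proof}

\section{A family of automorphic forms}

From now on $D$ is a central division algebra of degree $n\geqslant2$ over an extension $F$ of $\Q_p$ of degree $f$. We shall apply Section 3 to the Lie algebra $D$, with
$$d=fn^2,\qquad b=fn(n+1)/2.$$

Choose distinct primes $q_1,q_2\equiv-1\pmod{8p}$, and a totally real field having $F$ as a completion. Let $F^+$ be obtained from this field by adjoining $\sqrt{q_1q_2}$, and put $E=F^+(\sqrt{-q_1})$. Then $[F^+:\Q]$ is even, $E/F^+$ is unramified at all finite places, and the places over $p$ split in $E$. Moreover $F^+$ has a place $v$ with completion $F$. Fix a place $\tilde v$ of $E$ over $v$, and two more split places $v',v''$ of $F^+$ prime to $p$. We write $\Ad$ for the adeles of $F^+$.

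We use two unitary groups in $n$ variables for $E/F^+$, both compact at all infinite places. The first, $\G^*$, is quasi-split at all finite places. The second, $\G$, is attached to a division algebra over $E$ with an involution of the second kind. This algebra is isomorphic to $D$ at $\tilde v$, is a division algebra over $v$ and $v'$, and is split elsewhere. The group $\G$ is quasi-split at the finite places other than $v,v'$. Both groups exist because $[F^+:\Q]$ is even and we have chosen two ramified places (see \cite[\S3.3]{CHT}). We have $\G(F_v^+)=D^\times$.

Let us recall two results on base change.

\begin{theorem}[{\cite[Cor.~5.3, Thms.~5.4, 5.9]{La}}]\label{BC}
Let $\sigma$ be an automorphic representation of $\G^*(\Ad)$ which is supercuspidal at a split place and has a hyperspecial fixed vector at every inert place. Then $\sigma$ has multiplicity one. It has a base change $\Pi$, which is a conjugate self-dual cuspidal representation of $\GL_n(\Ad_E)$ compatible with $\sigma$ at all places.
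\end{theorem}

\begin{theorem}[L.~Clozel; {\cite[Prop.~3.3.2]{CHT}}]\label{descent}
Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_n(\Ad_E)$ which is supercuspidal over $v,v'$ and has the infinitesimal character of an algebraic representation. Then there is an automorphic representation $\pi$ of $\G(\Ad)$ with the following properties.
\begin{itemize}
\item[(i)] At the split places $\pi$ agrees with $\Pi$; at $v,v'$ this is understood through the Jacquet--Langlands correspondence.
\item[(ii)] The infinitesimal character of $\pi_\infty$ corresponds to that of $\Pi_\infty$.
\item[(iii)] At each inert place where $\Pi$ is unramified, $\pi$ has a fixed vector for some hyperspecial subgroup.
\end{itemize}
\end{theorem}

There are $f$ embeddings $E\to\mathbb C=\overline\Q_p$ inducing $\tilde v$. They define homomorphisms to $\GL_n(\mathbb C)^f$ from the groups of real points of $\G^*$ and of $\G$. By a \emph{weight of degree $\leqslant k$} we mean an irreducible polynomial representation $V$ of $\GL_n(\mathbb C)^f$ of total degree at most $k$. Counting Gelfand--Tsetlin patterns, we get
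\begin{equation}\label{GT}
ck^b\leqslant\sum_{\deg V\leqslant k}\dim V\leqslant Ck^b.
\end{equation}

Fix a compact open subgroup $U^*=\prod U_x^*$ of $\G^*(\Ad^\infty)$ which is torsion-free at $v''$ and hyperspecial elsewhere. Let $\theta$ be an irreducible representation of $U^*$ inflated from cuspidal representations of $\GL_n$ over the residue fields at $v$ and $v'$. By the theory of depth zero types, if $\sigma$ contains $\theta$, then $\sigma_v$ and $\sigma_{v'}$ are unramified twists of fixed supercuspidal representations.

Denote by $\cF_k$ the set of base changes of those $\sigma$ which contain $\theta$ and for which $\sigma_\infty$ is a weight of degree $\leqslant k$.

\begin{lemma}\label{many}
We have $ck^b\leqslant|\cF_k|\leqslant Ck^b$.
\end{lemma}

\begin{proof}
The group $U^*\times\G^*(F^+\otimes\mathbb R)$ acts on $\G^*(F^+)\backslash\G^*(\Ad)$ freely, with a finite number $h^*$ of orbits. So $\theta\otimes V$ occurs in the space of automorphic forms with multiplicity $h^*\dim\theta\dim V$.

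A representation $\sigma$ containing $\theta$ is determined by its base change, since unramified base change is injective on Satake parameters. It occurs once by Theorem \ref{BC}. The multiplicity of $\theta$ in its finite part is bounded independently of $\sigma$, by uniform admissibility \cite{Be} at $v,v',v''$. It remains to use \eqref{GT}.
\end{proof}

\begin{lemma}\label{level}
There are a lattice $\fL=p^aO_D$ with $a\geqslant1$ and finitely many compact open subgroups $U_1,\dots,U_m\subset\G(\Ad^\infty)$ with the following properties.
\begin{itemize}
\item[(i)] The $U_i$ are products of local subgroups and agree at all split places. They are hyperspecial outside $v,v',v''$ and equal to $G=\exp(p^2\fL)$ at $v$.
\item[(ii)] For every $k$ and every $\Pi\in\cF_k$, the representation $\pi$ of Theorem \ref{descent} can be chosen to have a fixed vector for one of the $U_i$.
\end{itemize}
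\end{lemma}

\begin{proof}
The components $\pi_v$ and $\pi_{v'}$ are unramified twists of fixed representations. So they are trivial on fixed open subgroups, and we choose $a$ accordingly. At the other split places $\pi$ has the level $U_x^*$. Thus $\pi$ has a fixed vector for a subgroup $U$ which is prescribed at all split places and is hyperspecial at the inert ones.

All such $U$ are conjugate under $\G^{\rm ad}(\Ad^\infty)$. By finiteness of class numbers \cite[Thm.~5.1]{PR}, they fall into finitely many classes under $\G^{\rm ad}(F^+)$. Let the $U_i$ represent these classes. Twisting $\pi$ by an element of $\G^{\rm ad}(F^+)$ preserves automorphy. It does not change the components at split or infinite places, where this element acts by an inner automorphism. This proves (ii).
\end{proof}

Consider the profinite set and its module of measures
$$\cX=\bigsqcup_i\G(F^+)\backslash\G(\Ad^\infty)/U_i^v,\qquad M=\Z_p[[\cX]].$$
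The group $G$ acts on $\cX$ with finitely many orbits and finite stabilizers. It is torsion-free, so $M$ is a free $\Z_p[[G]]$-module of some finite rank $h$.

Call a place $w$ of $E$ \emph{good} if it is split over $F^+$ and does not lie over $p$, $v'$ or $v''$. Let $q_w$ be its norm and $\varpi_w$ a uniformizer. A partition $\nu$ with at most $n$ parts defines the Hecke operator $t_{w,\nu}$ of the double coset of $\operatorname{diag}(\varpi_w^{\nu_1},\dots,\varpi_w^{\nu_n})\in\GL_n(E_w)$. These operators generate a commutative ring $T$. It acts on functions on $\cX$ and, by transposition, on $M$.

A \emph{monomial} is a product $t$ of operators $t_{w,\nu}$. Its \emph{norm} $Nt$ is the product of the corresponding numbers $q_w^{|\nu|}$.

Let $P_k$ be the space of $\overline\Q_p$-valued polynomials of degree $\leqslant k$ on the $\Q_p$-space $D$. Let $W_k$ be the space of functions $\psi$ on $\cX$ such that, for every $x$, the function $g\mapsto\psi(xg)$ on $G$ is given by some $\psi_x\in P_k$. Put $\varphi(x)(z)=\psi_x(x_v^{-1}z)$. This identifies $W_k$, as a $T$-module, with the space of maps
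\begin{equation}\label{forms}
\varphi:\bigsqcup_i\G(\Ad^\infty)/U_i\longrightarrow P_k,\qquad \varphi(\gamma x)=\gamma\varphi(x)\quad(\gamma\in\G(F^+)),
\end{equation}
where $\gamma$ acts on $P_k$ by left translation.

This action factors through the compact group of real points. Hence $W_k$ carries a positive definite Hermitian form for which the adjoint of $t_{w,\nu}$ is $t_{\bar w,\nu}$. In particular $T$ is diagonalizable on $W_k$, and the adjoint $t^*$ of a monomial is a monomial of the same norm.

The dual of every weight of degree $\leqslant k$ embeds in $P_k$. So by Lemma \ref{level} the system of eigenvalues $y_\Pi$ of each $\Pi\in\cF_k$ occurs in $W_k$.

\begin{lemma}\label{points}
Every system of eigenvalues $y$ of $T$ in $W_k$ is a point of $M$.
\end{lemma}

\begin{proof}
The $\Z_p$-valued functions form a $T$-stable lattice spanning $W_k$, so $y$ takes values in some $O$. Let $\psi$ be an $L$-valued eigenfunction.

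The action of $\fL$ on polynomials by infinitesimal right translations preserves the polynomials with integral coefficients in a basis of $O_D$. So the action of $G$ by right translations extends to a continuous action of $\cA$. Let $x_1,\dots,x_h$ represent the $G$-orbits in $\cX$. The formula $\sum x_i\otimes a_i\mapsto\sum(a_i\psi_{x_i})(1)$ defines a nonzero continuous functional on $\cM$, which extends integration of $\psi$. The span of $M$ is dense in $\cM$, so this functional factors through $S_y$.
\end{proof}

\section{Separation of Hecke eigenvalues}

We first separate the members of $\cF_k$ by operators whose norms are polynomial in $k$, following the method of \cite{DK}.

\begin{proposition}\label{indep}
Let $k$ be large and $R=|\cF_k|$. There are monomials $t_1,\dots,t_R$ of norm at most $k^C$ such that the matrix $(y_\Pi(t_i))$, where $\Pi$ runs over $\cF_k$, is invertible.
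\end{proposition}

\begin{proof}
The members of $\cF_k$ are tempered at all finite places \cite[Cor.~VII.1.11]{HT}. Their levels are bounded, so their analytic conductors are at most $k^C$. Being conjugate self-dual, no two of them differ by a twist $|\det|^{i\tau}$ with $\tau\neq0$.

We use the following properties of the finite part of the Rankin--Selberg $L$-function (see \cite{Br}). The function $L(z,\Pi\times\widetilde\Pi')$ is holomorphic, apart from a simple pole at $z=1$ when $\Pi=\Pi'$. It is bounded by $(k(1+|z|))^C$ for $\operatorname{Re}z\geqslant3/4$ and $|z-1|\geqslant1/8$. The residue at the pole is at least $k^{-C}$ \cite[Thm.~3]{Br}.

Let $L^*$ be the part of the Euler product taken over the good places. The omitted factors belong to a fixed finite set of places and to the inert places, whose norms are squares. By temperedness, their product and its inverse are holomorphic and uniformly bounded for $\operatorname{Re}z\geqslant3/4$. So $L^*$ has the same properties as $L$.

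Let $\boldsymbol\nu=(\nu_w)$ be a family of partitions with at most $n$ parts, indexed by the good places and almost all empty. Put
$$N\boldsymbol\nu=\prod_w q_w^{|\nu_w|},\qquad a_\Pi(\boldsymbol\nu)=\prod_w s_{\nu_w}(\Pi_w),$$
where $s_\nu(\Pi_w)$ is the Schur polynomial of the Satake parameters. By Cauchy's identity,
$$L^*(z,\Pi\times\widetilde\Pi')=\sum_{\boldsymbol\nu}a_\Pi(\boldsymbol\nu)\overline{a_{\Pi'}(\boldsymbol\nu)}(N\boldsymbol\nu)^{-z}.$$

Fix a nonzero smooth function $\omega\geqslant0$ with compact support in $(0,1)$. Mellin inversion and a shift of the contour to $\operatorname{Re}z=3/4$ give
$$\sum_{\boldsymbol\nu}a_\Pi(\boldsymbol\nu)\overline{a_{\Pi'}(\boldsymbol\nu)}\,\omega(N\boldsymbol\nu/X)=\rho_{\Pi,\Pi'}X+\varepsilon_{\Pi,\Pi'},\qquad |\varepsilon_{\Pi,\Pi'}|\leqslant k^CX^{3/4}.$$
Here $\rho_{\Pi,\Pi}\geqslant k^{-C}$, and $\rho_{\Pi,\Pi'}=0$ for $\Pi\neq\Pi'$.

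Since $R\leqslant Ck^b$, this matrix is strictly diagonally dominant when $X$ is a sufficiently large fixed power of $k$. Then the vectors $(a_\Pi(\boldsymbol\nu))_{N\boldsymbol\nu\leqslant X}$ are linearly independent. Finally, $s_\nu$ is a linear combination of the Satake transforms of the $t_{w,\mu}$ with $|\mu|=|\nu|$ \cite[Ch.~V]{Ma}. Hence the $y_\Pi$ are linearly independent on the set of monomials of norm at most $X$.
\end{proof}

To pass to a $p$-adic estimate we need to bound the heights of traces. Denote by $E'$ the Galois closure of $E$ over $\Q$.

\begin{lemma}\label{trace}
For a monomial $t$ of norm $N$, the number $\tr(t|W_k)$ lies in $E'$. Its conjugates have absolute value at most $hN^n\dim P_k$, and $N^k\tr(t|W_k)$ is an algebraic integer.
\end{lemma}

\begin{proof}
A lattice in $E_w^n$ has fewer than $q_w^n$ sublattices of index $q_w$. So $t$ is a sum of at most $N^n$ right translations by elements $g$. For each of them the matrices $Ng^{\pm1}$ are integral at all good places.

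By \eqref{forms}, $\tr(t|W_k)$ is a sum of at most $hN^n$ terms $\tr(\gamma|P_k)$, where $\gamma\in\G(F^+)$ is adelically conjugate to an element of some $gU_i$. Let $\alpha$ be a root of the reduced characteristic polynomial of $\gamma$. Then $N\alpha^{\pm1}$ are algebraic integers. All conjugates of $\alpha$ have absolute value $1$, since $\G$ is compact at infinity.

The number $\tr(\gamma|P_k)$ is a sum of $\dim P_k$ products, each involving at most $k$ conjugates of the numbers $\alpha^{-1}$. For each of the $f$ embeddings of $E$ it is symmetric in the corresponding roots, so it lies in $E'$. The lemma follows.
\end{proof}

\begin{theorem}\label{separation}
Let $k$ be large, and let $t_1,\dots,t_R$ be as in Proposition \ref{indep}. There are points $y_1,\dots,y_R$ of $M$ such that
$$\val\det(y_l(t_i))\leqslant CRk\log k.$$
\end{theorem}

\begin{proof}
Consider the Gram determinant $\Gamma=\det\bigl(\tr(t_it_l^*|W_k)\bigr)$. Choose a basis of $T$-eigenvectors in $W_k$. By the Cauchy--Binet formula,
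\begin{equation}\label{CB}
\Gamma=\sum_Y\det(y(t_i))_{y\in Y}\cdot\det(y(t_i^*))_{y\in Y}.
\end{equation}
Here $Y$ runs over the $R$-element subsets of the basis, and each vector is replaced by its system of eigenvalues. The two factors of each term are complex conjugate, and by Proposition \ref{indep} some term is nonzero. Hence $\Gamma>0$.

By Lemma \ref{trace}, the number $\Gamma'=\Gamma\prod_i(Nt_i)^{2k}$ is a nonzero algebraic integer of $E'$. Its conjugates have absolute value at most $R!\,(k^C)^R\,k^{CkR}$. The field $E'$ is fixed and $R\leqslant Ck^b$. Taking the norm to $\Q$, we obtain
$$\val(\Gamma)\leqslant\val(\Gamma')\leqslant\log_p|N_{E'/\Q}\Gamma'|\leqslant CRk\log k.$$

Some term of \eqref{CB} has valuation at most $\val(\Gamma)$. Its second factor is $p$-adically integral, so its first factor satisfies the required inequality. The systems of eigenvalues in this term are points of $M$ by Lemma \ref{points}.
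\end{proof}

\section{The lower bound}

\begin{theorem}\label{division}
Let $D$ be a central division algebra of degree $n\geqslant2$ over an extension of $\Q_p$ of degree $f$. Then
$$\kappa(\fsl_1(D))\geqslant\beta(\fsl_1(D))+1=f\Bigl(\frac{n(n+1)}2-1\Bigr)+1.$$
\end{theorem}

\begin{proof}
We have $0<b<d$, because $n\geqslant2$. Lemma \ref{many} and Theorem \ref{separation} verify the assumptions of Corollary \ref{criterion}. Hence $\kappa(D)\geqslant b+1$. As a Lie algebra $D=\fsl_1(D)\oplus\Q_p^f$, so \eqref{central} gives $\kappa(\fsl_1(D))\geqslant b+1-f$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For every compact $p$-adic analytic group $G$ with Lie algebra $\g$ we have
$$\Kdim\F_p[[G]]\geqslant\beta(\g)+r(\g)+s(\g).$$
\end{theorem}

\begin{proof}
By Lemma \ref{sub}, $\kappa(\g)\geqslant\dim\rad\g+\kappa(\g/\rad\g)$. So we may assume that $\g$ is semisimple. Apply the same lemma to a chain of $r$ parabolic subalgebras above $\p$, and then to the ideals of $\p$. Together with Theorem \ref{division} this gives
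\begin{align*}
\kappa(\g)\geqslant r+\kappa(\p)&\geqslant r+\dim\rad\p+\sum_i\kappa(\m_i)\\
&\geqslant r+\dim\rad\p+\sum_i(\beta(\m_i)+1)=r+\beta(\g)+s.\qedhere
\end{align*}
\end{proof}

\begin{corollary}
We have $\kappa(\g)\geqslant\lambda(\g)+s(\g)$. In particular $\kappa(\g)>\lambda(\g)$ whenever $\g/\rad\g$ is not quasi-split. For every $p$ the ratio $\kappa/\lambda$ is unbounded on absolutely simple Lie algebras.
\end{corollary}

\begin{proof}
By Proposition \ref{length} and Lemma \ref{aniso} we have $\lambda\leqslant\beta+r$, which gives the first assertion. For $D$ of prime degree $n$ over $\Q_p$, the algebra $\fsl_1(D)$ has $\lambda=n$ and $\kappa\geqslant n(n+1)/2$.
\end{proof}

\begin{corollary}
For every infinite $G$ we have $\frac12\dim G<\Kdim\F_p[[G]]\leqslant\dim G$. The upper bound is attained if all simple ideals of $\g/\rad\g$ are three-dimensional. In particular it is attained whenever $\dim G\leqslant5$.
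\end{corollary}

\begin{proof}
The upper bound is proved in \cite{A}, and $\beta(\g)>\frac12\dim\g$ for $\g\neq0$. A three-dimensional simple algebra has $\beta=2$ and $r+s=1$. So under the stated assumption $\beta+r+s=\dim\g$. Finally, a nonzero semisimple algebra of dimension at most $5$ is three-dimensional.
\end{proof}

\end{document}
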